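\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Pointwise Ergodic Theorems for Multiplicative Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(T_r)$ be an arbitrary measure-preserving action of the multiplicative group of positive rationals. We prove that the averages $N^{-2}\sum_{m,n\le N}f(T_{m/n}x)$ converge almost everywhere for all $f\in L^p$ with $p>p_*=1.2574\ldots$, where $p_*$ solves $(p-1)^{p-1}=(p-\frac12)^p$. This fails for every $p<p_*$. For actions by involutions, the averages $N^{-1}\sum_{n\le N}f(T_nx)$ converge almost everywhere when $p>2$, and this fails for $p=2$. These are almost everywhere forms of the mean value theorems of Hal\'asz and Wirsing. In contrast with averages along $\Omega(n)$, no weights are needed.
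\end{abstract}

\maketitle

\section{Introduction}

A \emph{multiplicative action} on a probability space $(X,\mu)$ is a family $(T_r)_{r\in\Q_+}$ of invertible measure-preserving maps with $T_{rs}=T_rT_s$. The basic example is $T_{m/n}=T^{\Omega(m)-\Omega(n)}$, where $T$ is a single transformation and $\Omega$ counts prime factors with multiplicity. Other examples are rotations of the circle by completely multiplicative functions, and the dilations $x\mapsto rx$ of the solenoid $\widehat\Q$. This paper asks when averages of such an action, taken in the usual order of the integers, converge almost everywhere.

Bergelson and Richter \cite{BR} showed that $T^{\Omega(n)}x$ is equidistributed for every point $x$ of a uniquely ergodic system. Loyd showed that the corresponding analogue of Birkhoff's theorem is false, and Loyd and Mondal found that a much weaker average restores it.

\begin{theorem}[\cite{Loyd,LM}]\label{thm:LM}
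In a non-atomic ergodic system, the Ces\`aro averages and the logarithmic averages of $f(T^{\Omega(n)}x)$ each diverge almost everywhere for some indicator function $f$. For every $f\in L^1(\mu)$, the averages with weights $1/(n\log n)$ converge almost everywhere.
\end{theorem}

Parts of this theorem have since been extended to number fields \cite{CD} and to other sequences with a Gaussian local law \cite{BRR}; see \cite{BMS} for weighted theorems along Hardy field sequences. These results concern the iterates of one transformation. For general actions the picture is worse. Marstrand \cite{Marstrand} disproved Khintchine's conjecture that the averages of $f(nx)$ on the circle converge almost everywhere for bounded $f$ (see also \cite{Bourgain88}). Moreover, no choice of weights works for all actions (Remark \ref{rem:weights}).

The obstruction in Theorem \ref{thm:LM} is a drift: the mean of $\Omega(n)$ grows faster than its standard deviation. The drift cancels if we average over ratios. Our main result is that Ces\`aro averages then converge for \emph{every} multiplicative action. Let $p_*=1.2574\ldots$ be the unique solution $p>1$ of
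\[
(p-1)^{p-1}=\big(p-\tfrac12\big)^p .
\]

\begin{theorem}\label{thm:ratio}
Let $(T_r)$ be a multiplicative action and let $p>p_*$. For every $f\in L^p(\mu)$, the averages
\begin{equation}\label{eq:ratio}
\frac1{N^2}\sum_{m,n\le N}f(T_{m/n}x)
\end{equation}
converge almost everywhere, and their maximal function has $L^p$ norm at most $C_p\norm f_p$.
\end{theorem}

An action by involutions has no drift to cancel, and one variable is then enough.

\begin{theorem}\label{thm:inv}
Let $(T_r)$ be a multiplicative action with $T_r^2=\mathrm{id}$ for all $r$, and let $p>2$. For every $f\in L^p(\mu)$, the averages
\begin{equation}\label{eq:inv}
\frac1N\sum_{n\le N}f(T_nx)
\end{equation}
converge almost everywhere, and their maximal function has $L^p$ norm at most $C_p\norm f_p$.
\end{theorem}

For the rotation by a completely multiplicative function $g$ of modulus one, Theorem \ref{thm:ratio} says that $|N^{-1}\sum_{n\le N}g(n)|$ converges, which is a consequence of Hal\'asz's theorem \cite{Halasz}. On a two-point space, Theorem \ref{thm:inv} is Wirsing's theorem \cite{Wirsing} for completely multiplicative functions with values $\pm1$. Through the spectral theorem, those classical results give convergence in norm and identify the limit. Two-variable averages of multiplicative actions also underlie recent work on partition regularity \cite{FKM}. We know of no earlier almost everywhere theorem for \eqref{eq:ratio} or \eqref{eq:inv} in this generality. The averages are not taken over F\o lner sets, so Lindenstrauss's theorem \cite{Lindenstrauss} does not apply.

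In Section \ref{sec:sharp}, we show that neither exponent can be lowered.

\begin{theorem}\label{thm:sharp}
Let $X=\{0,1\}^{\{\text{primes}\}}$ carry Haar measure, and for each prime $q$ let $T_q$ flip the $q$-th coordinate.
\begin{enumerate}
\item For each $1\le p<p_*$ there is $f\in L^p$ for which the averages \eqref{eq:ratio} are unbounded almost everywhere.
\item There is $f\in L^2$ for which the averages \eqref{eq:inv} are unbounded almost everywhere.
\end{enumerate}
\end{theorem}

We do not decide the endpoint $p=p_*$ of Theorem \ref{thm:ratio}.

The proof of Theorems \ref{thm:ratio} and \ref{thm:inv}, in Section \ref{sec:main}, has three steps. First, a further logarithmic average over $N$ converges for every $p>1$. This step adapts Rota's martingale argument \cite{Rota}, which Bufetov \cite{Bufetov} used for spheres in free groups, to the infinitely divisible zeta distribution. Second, we compare suitable averages at scale $N$ with those at scale $Nq$ or $Nq^2$, for primes $q$. Comparisons of this kind go back to Hildebrand's proof of Wirsing's theorem \cite{Hildebrand}. They give information only for most $N$.

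The third and main step passes from most $N$ to all $N$. On a space that records $\log N$ together with $x$, the exceptional scales form a sparse set. From a typical point of a sparse set, at most half of the moves made by a typical prime stay in the set. Each range of primes therefore contracts the exceptional part by a definite amount in $L^p$. The critical exponents mark where this contraction outweighs the cost of taking a supremum.

We record two consequences. The \emph{height} of a reduced fraction $m/n$ is $\max(m,n)$.

\begin{corollary}\label{cor:height}
For every multiplicative action and every $f\in L^p$ with $p>p_*$, the averages of $f(T_rx)$ over the positive rationals $r$ of height at most $N$ converge almost everywhere. For the dilations of $\widehat\Q$, the limit is $\int f\,d\mu$.
\end{corollary}

\begin{corollary}\label{cor:additive}
Let $T$ be invertible and measure-preserving, let $a:\N\to\Z$ be any completely additive function, and let $f\in L^p$ with $p>p_*$. Then $N^{-2}\sum_{m,n\le N}f(T^{a(m)-a(n)}x)$ converges almost everywhere. If $a=\Omega$ and $T$ is ergodic, the limit is $\int f\,d\mu$.
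\end{corollary}

\section{Background and Notation}

The letter $q$ always denotes a prime, and $p'$ is the exponent conjugate to $p$. Implied constants may depend on fixed parameters such as $p$ and $\theta$, but never on the action, the function or the scale $L$. A scale is \emph{dyadic} if it lies in $\{1,2,4,\dots\}$.

\subsection{Multiplicative actions}

We treat both theorems at once using a parameter $k\in\{1,2\}$. Let $\bn\in\N^k$.
\begin{itemize}
\item If $k=2$, the action is arbitrary and $T_\bn=T_{n_1/n_2}$.
\item If $k=1$, the action is by involutions and $T_\bn=T_{n_1}$.
\end{itemize}
Write $|\bn|=\prod_i n_i$ and $\one=(1,\dots,1)$. Logarithms, exponentials and inequalities of vectors are read coordinatewise. For $u\ge0$ put
\[
A_uf(x)=e^{-ku}\sum_{\bn\le e^u\one}f(T_\bn x).
\]
The averages in the two theorems are $A_{\log N}f$. For $0\le s\le1$,
\begin{equation}\label{eq:reg}
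A_uf\ll A_{u+s}f\quad\text{if }f\ge0,\qquad
|A_{u+s}f-A_uf|\ll s+e^{-u}\quad\text{if }|f|\le1 .
\end{equation}

For $1<p<\infty$ let $z_p=(1/p)^{1/p}(1/p')^{1/p'}\in[\frac12,1)$. This is the best constant in
\begin{equation}\label{eq:young}
ab^{p-1}\le z_p(a^p+b^p)\qquad(a,b\ge0).
\end{equation}
The condition we shall need is
\begin{equation}\label{eq:crit}
k(1-z_p)>1/p .
\end{equation}
As a function of $1/p\in[0,1]$, the difference $k(1-z_p)-1/p$ is strictly concave, vanishes at $0$, is positive near $0$, and equals $-1$ at $1$. So it has exactly one interior zero. Since $pz_p=(p-1)^{(p-1)/p}$, this zero is given by $(p-1)^{p-1}=(p-1/k)^p$. Thus \eqref{eq:crit} means $p>p_*$ when $k=2$, and $p>2$ when $k=1$.

\subsection{The extended space}

Let $Y=X\times\R^k$, with the product of $\mu$ and Lebesgue measure. Define commuting measure-preserving maps of $Y$ by
\[
\sigma_\bn(x,h)=(T_\bn x,\,h-\log\bn),\qquad \tau_s(x,h)=(x,\,h+s\one),
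\]
and put $S_\bn F=F\circ\sigma_\bn$. We write $\sigma_{n,i}$ and $S_{n,i}$ when $\bn$ has $n$ in position $i$ and $1$ elsewhere. An \emph{averaging operator} is a countable convex combination of the $S_\bn$. Averaging operators are positive contractions of $L^p(Y)$, and they commute with each other and with translations in $h$.

Put $\alpha_q=\sigma_{q,1}$, $\beta_q=\sigma_{q,k}$ and $s_q=(2/k)\log q$. In both cases the absence of drift is expressed by the identity
\begin{equation}\label{eq:key}
\alpha_q\beta_q=\tau_{-s_q}.
\end{equation}

\subsection{Obstructions to convergence}

The following classical example shows that the remedy in Theorem \ref{thm:LM} does not extend to all actions.

\begin{remark}\label{rem:weights}
Fix non-negative, non-increasing weights with divergent sum. Take disjoint finite sets of primes $\mathcal P_1,\mathcal P_2,\dots$ with reciprocal sums $\lambda_1,\lambda_2,\dots$. Let $g$ be completely multiplicative, with $g(q)=e^{\pi\mathrm i/\lambda_j}$ on $\mathcal P_j$ and $g(q)=1$ elsewhere. If only the first $J$ sets were present, $g$ would have Ces\`aro mean, and hence weighted mean,
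\[
\prod_{j\le J}\prod_{q\in\mathcal P_j}\frac{q-1}{q-g(q)} .
\]
The inner product tends to $-1$ as $\lambda_j$ and $\min\mathcal P_j$ grow. We may therefore keep this mean within $1/4$ of $(-1)^J$, and start $\mathcal P_{J+1}$ only after the weighted averages have come within $1/4$ of it. For the rotation $T_rx=g(r)x$ of the unit circle and $f(x)=x$, the weighted averages of $f(T_nx)$ then diverge everywhere.
\end{remark}

Theorem \ref{thm:sharp} will be deduced from the failure of a maximal inequality.

\begin{lemma}[\cite{Sawyer}]\label{lem:sawyer}
Let $X$ be a compact metrizable abelian group with Haar measure, let $\nu_N$ be finitely supported probability measures on $X$, and let $1\le p<\infty$. If $f\mapsto\sup_N|f|*\nu_N$ is not of weak type $(p,p)$, then $\sup_Nf*\nu_N=\infty$ almost everywhere for some non-negative $f\in L^p$.
\end{lemma}

\section{Primes and Divisor Functions}

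\subsection{Classical results}

The facts quoted here can be found in \cite{Tenenbaum}. Let $\cQ(a,b)=\{q:a<\log q\le b\}$. Averages $\E_q$ over such a set are taken with weights proportional to $1/q$. With $\Lambda$ the von Mangoldt function, the estimates of Chebyshev and Mertens give, for $s\ge0$ and fixed $\lambda>1$,
\begin{equation}\label{eq:cheb}
\sum_{s\le\log n\le s+1}\frac{\Lambda(n)}n\ll1,\qquad
\lim_{\ell\to\infty}\sum_{q\in\cQ(\ell,\lambda\ell)}\frac1q=\log\lambda .
\end{equation}
In particular, for $q$ drawn from $\cQ(\ell,\lambda\ell)$, the number $s_q$ falls in any given unit interval with probability $O_\lambda(1/\ell)$. By the Prime Number Theorem, $\sum_{q\in\cQ(s,s+\eta)}1/q\sim\eta/s$ as $s\to\infty$, for fixed $\eta>0$.

For $0<\theta\le1$, define $d_\theta(n)\ge0$ by $\zeta(s)^\theta=\sum_nd_\theta(n)n^{-s}$. The Selberg--Delange theorem gives
\begin{equation}\label{eq:SD}
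\sum_{n\le N}d_\theta(n)\sim\frac{N(\log N)^{\theta-1}}{\Gamma(\theta)},\qquad
\sum_{\substack{n\le N\\ n\text{ squarefree}}}\theta^{\Omega(n)}\asymp N(\log 2N)^{\theta-1}\quad(N\ge1).
\end{equation}

\begin{lemma}\label{lem:pairs}
For each $0<z\le1$ there is $K>1$ such that, for all $A,B\ge1$,
\[
\sum_{\substack{A/K<a\le A,\ B/K<b\le B\\ ab\text{ squarefree}}}z^{\Omega(ab)}\gg AB(\log2A\cdot\log2B)^{z-1}.
\]
\end{lemma}

\begin{proof}
Let $s(N)$ be the second sum in \eqref{eq:SD}, with $\theta=z$. Then $s(tN)\ll t^{3/4}s(N)$ for $0<t\le1$. Let $c(A,B)$ be the sum in the lemma without the lower bounds on $a$ and $b$. Sorting pairs of squarefree numbers by their greatest common divisor gives
\[
s(A)s(B)\le\sum_{g\ge1}c(A/g,B/g)\le G\,c(A,B)+O(G^{-1/2})s(A)s(B)
\]
for any $G\in\N$. Hence $c(A,B)\gg s(A)s(B)$. The pairs with $a\le A/K$ or $b\le B/K$ contribute $O(K^{-3/4})s(A)s(B)$, so any large $K$ works.
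\end{proof}

\subsection{Zeta weights}\label{ss:zeta}

For $L\ge1$ put $\zeta_L=\zeta(1+1/L)\in[L,L+1]$. With $d_\theta(\bn)=\prod_id_\theta(n_i)$, define the averaging operator
\begin{equation}\label{eq:Z}
Z_L^\theta=\zeta_L^{-k\theta}\sum_{\bn}\frac{d_\theta(\bn)}{|\bn|^{1+1/L}}S_\bn
=\exp\Big(\theta\sum_{i\le k}\sum_{n\ge2}\frac{\Lambda(n)}{n^{1+1/L}\log n}(S_{n,i}-I)\Big).
\end{equation}
The second expression is the Euler product. Its coefficients increase with $L$. So for $L'>L$, the probability weights defining $Z^\theta_{L'}$ are the multiplicative convolution of those defining $Z_L^\theta$ with another probability measure. In particular,
\begin{equation}\label{eq:step}
Z_{2L}^\theta=\Big(\frac{\zeta_L}{\zeta_{2L}}\Big)^{k\theta}e^{\theta B_L}Z_L^\theta,\qquad
B_L=\sum_{i\le k}\sum_{n\ge2}\frac{\Lambda(n)}{n\log n}\big(n^{-1/(2L)}-n^{-1/L}\big)S_{n,i}.
\end{equation}

Now fix $0<\theta<1$ and put $\eps=1-\theta$. We shall use $Z_L^\eps$ to compare scales and $Z_L^\theta$ to remove exceptional scales. Lift a function $f$ on $X$ to $\tilde f(x,h)=f(x)e^{-\sum_ih_i}1_{h\ge0}$, and for $h\ge0$ define
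\[
\rho_L=Z_L^\eps\tilde1,\qquad F_L=\frac{Z_L^\eps\tilde f}{\rho_L},\qquad w_L=\rho_L\prod_{i\le k}h_i .
\]
All three are set equal to zero for other $h$. Explicitly,
\begin{equation}\label{eq:rho}
\rho_L(h)=\prod_{i\le k}\zeta_L^{-\eps}e^{-h_i}\sum_{n\le e^{h_i}}d_\eps(n)n^{-1/L},
\end{equation}
which is a probability density. The value $F_L(x,h)$ is the average of $f(T_\bn x)$ over $\bn\le e^h$ with weights $d_\eps(\bn)|\bn|^{-1/L}$.

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item On $[0,6L]^k$ we have $\rho_L\gg L^{-k}$ and $w_L\ll1$. On $[L,6L]^k$ we have $w_L\gg1$.
\item As $L\to\infty$, uniformly on $[0,6L]^k$,
\[
w_L(h)=\Gamma(\eps)^{-k}\prod_{i\le k}(h_i/L)^\eps e^{-h_i/L}+o(1).
\]
\item The function $\Phi_L=Z_L^\theta(w_LF_L)$ satisfies
\begin{equation}\label{eq:Phi}
\Phi_L(x,h)=\zeta_L^{-k}e^{-\sum_ih_i}\sum_{\bn\le e^h}\frac{\prod_i(h_i-\theta\log n_i)}{|\bn|^{1/L}}f(T_\bn x).
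\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:SD}, the $i$-th factor of \eqref{eq:rho} is $\asymp L^{-\eps}(1+h_i)^{\eps-1}$ for $0\le h_i\le6L$. This gives (1), and shows that both sides of (2) are small when some $h_i/L$ is small. When $h_i\gg L$, the terms with $\log n\le h_i-\sqrt L$ are negligible, and the others have $n^{-1/L}\sim e^{-h_i/L}$. So (2) follows from \eqref{eq:SD}. For (3), expand both operators and use
\[
\sum_{ab=n}d_\eps(a)d_\theta(b)(h_i-\log b)=h_i-\theta\log n,
\]
which follows from $\zeta^\eps\zeta^\theta=\zeta$ and $\zeta^\eps(\zeta^\theta)'=\theta\zeta'$.
\end{proof}

\section{Proof of Theorems \ref{thm:ratio} and \ref{thm:inv}}\label{sec:main}

We state the three steps as propositions. The first treats logarithmic averages over the scale.

\begin{prop}\label{prop:log}
For every $p>1$, the operator $M_{\log}f=\sup_{L\ge1}\frac1L\int_0^LA_u|f|\,du$ is bounded on $L^p(\mu)$. For $f\in L^p(\mu)$, the limit $A_\infty f=\lim_{L\to\infty}\frac1L\int_0^LA_uf\,du$ exists almost everywhere.
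\end{prop}

The second says that $F_L$ is nearly invariant under the translations $\tau_{s_q}$, with errors that are summable over $L$. Write $Y_a=X\times[0,a]^k$.

\begin{prop}\label{prop:energy}
Let $1<p<\infty$, $0<\theta<1$ and $0<\delta\le1$. For non-negative $f\in L^p(\mu)$,
\[
\sum_{L\text{ dyadic}}L^{-k}\sum_{q\in\cQ(\delta L,2\delta L)}\frac1q\int_{Y_{2L}}\big|F_L^{p/2}-F_L^{p/2}\circ\tau_{s_q}\big|^2\ll_\delta\norm f_p^p .
\]
\end{prop}

The third turns an integral over scales into a supremum. Let $JF(x,h)=\int_{[0,1]^k}F(x,h+t)\,dt$.

\begin{prop}\label{prop:smooth}
Let $1<p<\infty$ and $0<\theta<1$ satisfy $k\theta(1-z_p)>1/p$. For dyadic $L$ and non-negative $E\in L^p(Y)$,
\[
\Big\lVert\sup_{u\in\R}JZ_L^\theta E(\cdot,u\one)\Big\rVert_{L^p(X)}\ll L^{-k/p}\norm E_{L^p(Y)} .
\]
\end{prop}

We first deduce the theorems from these propositions.

\begin{proof}[Proof of Theorems \ref{thm:ratio} and \ref{thm:inv}]
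We may assume $p<\infty$.

\emph{The maximal inequality.} By \eqref{eq:crit} we may fix $\theta$ as in Proposition \ref{prop:smooth}. Let $f\ge0$. Since $A_uf\le f$ for $u\le\frac12$, it suffices to consider $L/2\le u\le L$ with $L$ dyadic.

Each factor $h_i-\theta\log n_i$ in \eqref{eq:Phi} lies between $\eps h_i$ and $h_i$. Also, the value of $Z_L^\theta F$ at $h$ involves only values of $F$ at points $h'\le h$. Hence, by Lemma \ref{lem:weights},
\begin{equation}\label{eq:major}
A_uf(x)\ll J\Phi_L(x,u\one)\ll JZ_L^\theta(F_L1_{Y_{2L}})(x,u\one).
\end{equation}
Let $q$ range over $\cQ(L,2L)$, so that $L<s_q\le4L$ and $w_L\circ\tau_{s_q}\gg1$ on $Y_{2L}$. Since $a\ll b+|a^{p/2}-b^{p/2}|^{2/p}$ for $a,b\ge0$,
\[
F_L1_{Y_{2L}}\ll\E_q\,(w_LF_L)\circ\tau_{s_q}+E_L,\qquad
E_L=1_{Y_{2L}}\E_q\big|F_L^{p/2}-F_L^{p/2}\circ\tau_{s_q}\big|^{2/p}.
\]
By \eqref{eq:Phi}, \eqref{eq:reg} and \eqref{eq:cheb}, the first term contributes to \eqref{eq:major} the amount
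\[
\E_qJ\Phi_L\big(x,(u+s_q)\one\big)\ll\E_qA_{u+s_q+1}f(x)\ll\frac1L\int_0^{7L}A_sf(x)\,ds\ll M_{\log}f(x).
\]
Therefore
\[
\sup_uA_uf\ll f+M_{\log}f+\Big(\sum_{L\text{ dyadic}}\sup_u\big(JZ_L^\theta E_L(\cdot,u\one)\big)^p\Big)^{1/p}.
\]
By Proposition \ref{prop:smooth}, the integral of the last sum is $\ll\sum_LL^{-k}\norm{E_L}_p^p$. This is $\ll\norm f_p^p$ by Jensen's inequality and Proposition \ref{prop:energy}. Together with Proposition \ref{prop:log}, this proves the maximal inequality.

\emph{Convergence.} By the maximal inequality and linearity, we may assume $0\le f\le1$, so that $0\le F_L\le1$. Fix $\theta$ for which Proposition \ref{prop:smooth} holds with exponent $4$. Let $0<\delta\le1$, let $q$ now range over $\cQ(\delta L,2\delta L)$ with $L$ large and dyadic, and put
\[
E_L=1_{Y_{2L}}\E_q|F_L-F_L\circ\tau_{s_q}|\le1 .
\]
Proposition \ref{prop:energy} with exponent $2$ gives $\sum_LL^{-k}\norm{E_L}_4^4<\infty$. By Proposition \ref{prop:smooth},
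\begin{equation}\label{eq:null}
\sup_uJZ_L^\theta E_L(x,u\one)\to0\quad\text{for almost every }x .
\end{equation}

In the rest of the proof, implied constants do not depend on $\delta$, and $o(1)$ refers to $L\to\infty$ with $\delta$ fixed. Since $s_q\le4\delta L$, Lemma \ref{lem:weights}(2) gives $|w_L-w_L\circ\tau_{s_q}|\ll\delta^\eps+o(1)$ on $(-\infty,2L]^k$. On this region, therefore,
\[
\big|w_LF_L-\E_q\,(w_LF_L)\circ\tau_{s_q}\big|\ll E_L+\delta^\eps+o(1).
\]
Apply $Z_L^\theta$ and average over $h\in u\one+[0,\delta]^k$, where $L/2\le u\le L$. The term $E_L$ contributes at most $\delta^{-k}JZ_L^\theta E_L(x,u\one)$, which is $o(1)$ by \eqref{eq:null}. On the other hand, for $L/2\le s\le5L$ and $h\in s\one+[0,\delta]^k$, formula \eqref{eq:Phi} gives
\[
\Phi_L(x,h)=\phi(s/L)A_sf(x)+O(\delta)+o(1),\qquad\phi(t)=(\eps te^{-t})^k,
\]
because $\log n_i=s+o(L)$ for all but a proportion $o(1)$ of the terms. The function $\phi$ is Lipschitz, and is bounded below on $[\frac12,1]$. So for almost every $x$, uniformly in $L/2\le u\le L$,
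\[
A_uf(x)=\E_qA_{u+s_q}f(x)+O(\delta^\eps)+o(1).
\]
By \eqref{eq:reg} and the Prime Number Theorem,
\[
\E_qA_{u+s_q}f(x)=\frac1{\log2}\int_{\delta L}^{2\delta L}A_{u+2s/k}f(x)\,\frac{ds}s+o(1).
\]
By Proposition \ref{prop:log} and integration by parts, this is $A_\infty f(x)+o(1)$, again uniformly in $u$. Thus $\limsup_{u\to\infty}|A_uf-A_\infty f|\ll\delta^\eps$ almost everywhere. Let $\delta\to0$ along a sequence.
\end{proof}

\subsection{Proofs of Propositions \ref{prop:log} and \ref{prop:energy}}

\begin{proof}[Proof of Proposition \ref{prop:log}]
Fix $b\in\N$ and let $L$ run through the numbers $2^{j/b}$, $j\ge0$. By the observation after \eqref{eq:Z}, there are random integers $n_L$ with
\[
\mathbb P(n_L=n)=\zeta_L^{-k/2}d_{k/2}(n)n^{-1-1/L},
\]
each obtained from its predecessor by multiplying by an independent random integer. Independently, let $x$ have law $\mu$ and let $\xi$ be exponential with mean $1$. Put
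\[
W_L=T_{n_L}^{-1}x\quad(k=1),\qquad W_L=\big(T_{n_L}^{-1}x,\ \xi+\log n_L\big)\quad(k=2).
\]
The later terms of this sequence are functions of $W_L$ and of multipliers independent of $(x,W_L)$. Hence $\E[f(x)\mid W_L]=\E[f(x)\mid W_{L'},\,L'\ge L]$ is a reverse martingale. Let $R_Lf(x)$ be its conditional expectation given $x$. By Doob's theorems and dominated convergence, $\norm{\sup_L|R_Lf|}_p\le p'\norm f_p$, and $R_Lf$ converges almost everywhere.

To compute $R_L$, note that $T_{n_L}^{-1}x$ is independent of $(n_L,\xi)$. If $k=1$, it follows that $R_Lf(x)$ is the mean of $f(T_{m/n}x)=f(T_{mn}x)$ over two independent copies $m,n$ of $n_L$. Since $d_{1/2}*d_{1/2}=1$,
\[
R_Lf=\frac1{\zeta_L}\sum_n\frac{f\circ T_n}{n^{1+1/L}}=\frac{1+1/L}{\zeta_L}\int_0^\infty e^{-u/L}A_uf\,du .
\]
If $k=2$, the two copies are conditionally independent given $u=\xi+\log n_L$. The pair $(n_L,u)$ has density $\zeta_L^{-1}n^{-1/L}e^{-u}1_{n\le e^u}$, so
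\[
R_Lf=\frac1{\zeta_L}\int_0^\infty\frac{e^{-u}}{\sum_{n\le e^u}n^{-1/L}}\sum_{m,n\le e^u}\frac{f\circ T_{m/n}}{(mn)^{1/L}}\,du .
\]
In both cases $R_Lf\gg\frac1L\int_0^LA_uf\,du$ for $f\ge0$. Taking $b=1$ gives the maximal inequality.

For convergence we may now assume $|f|\le1$. Let $L\ge2$, and for $n\le e^u$ write $n^{-1/L}=e^{-u/L}(1+r_n)$. Then $r_n\ge0$ and $\sum_{n\le e^u}r_n\le e^u/(L-1)$, so the last integrand is $e^{-u/L}(A_uf+O(1/L+e^{-u}))$. Thus in both cases
\[
R_Lf=\frac1L\int_0^\infty e^{-u/L}A_uf\,du+O(1/L).
\]
These Abel means converge along $L=2^{j/b}$, and vary by $O(1/b)$ between consecutive such points. As $b$ is arbitrary, they converge as $L\to\infty$ through the reals. By the Hardy--Littlewood Tauberian theorem, a bounded function with convergent Abel means has convergent Ces\`aro means.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Put $U_L=F_L^{p/2}$ and $e_L=\int_Y\rho_LF_L^p$, so that $0\le e_L\le\norm f_p^p$. By \eqref{eq:step}, $Z_{2L}^\eps=\sum_\bn\pi_L(\bn)S_\bn Z_L^\eps$ for a probability measure $\pi_L$. This measure gives mass $\gg1$ to $\one$. For $q\in\cQ(\delta L,2\delta L)$, it gives mass $\gg_\delta1/q$ to each vector with $q$ in one position and $1$ elsewhere.

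For $a,b\ge0$ we have
\[
a^p-b^p-pb^{p-1}(a-b)\gg(a^{p/2}-b^{p/2})^2,
\]
since the ratio of the two sides extends to a positive continuous function of $a/b\in[0,\infty]$. Take $a=F_L(\sigma_\bn y)$ and $b=F_{2L}(y)$, multiply by $\pi_L(\bn)\rho_L(\sigma_\bn y)$, and sum over $\bn$. The linear term vanishes, because $b$ is the mean of the values $a$ with these weights. Integrating in $y$ gives
\[
\Delta_L:=e_L-e_{2L}\gg\sum_\bn\pi_L(\bn)\int_Y\rho_L\,\big|U_L-U_{2L}\circ\sigma_\bn^{-1}\big|^2 .
\]
By Lemma \ref{lem:weights}(1), with $\gamma_q$ standing for either $\alpha_q$ or $\beta_q$,
\[
\int_{Y_{6L}}|U_L-U_{2L}|^2+\sum_{q\in\cQ(\delta L,2\delta L)}\frac1q\int_{Y_{4L}}|U_L-U_{2L}\circ\gamma_q^{-1}|^2\ll_\delta L^k\Delta_L .
\]
The map $\gamma_q^{-1}$ preserves measure and sends $Y_a$ into $Y_{a+2L}$. So the triangle inequality gives
\[
\sum_q\frac1q\int_{Y_{4L}}|U_L-U_L\circ\gamma_q^{-1}|^2\ll_\delta L^k\Delta_L .
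\]
Using it once more, with $\tau_{s_q}=\beta_q^{-1}\alpha_q^{-1}$ from \eqref{eq:key}, gives
\[
\sum_q\frac1q\int_{Y_{2L}}|U_L-U_L\circ\tau_{s_q}|^2\ll_\delta L^k\Delta_L .
\]
Finally, the sum of $\Delta_L$ over dyadic $L$ telescopes to at most $\norm f_p^p$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:smooth}}

A \emph{line} is an orbit of the flow $(\tau_s)$. We parametrize lines by $s\mapsto(x,s)$ if $k=1$, and by $s\mapsto(x,(v+s,s))$ if $k=2$. The set of lines carries the measure $d\mu(x)$ or $d\mu(x)\,dv$. Let $\norm F_*$ be the $L^p$ norm, over the set of lines, of the supremum of $|F|$ along the line. H\"older's inequality on each line gives
\begin{equation}\label{eq:holder}
\Big\lVert\int_a^bF\circ\tau_s\,ds\Big\rVert_*\le(b-a)^{1/p'}\norm F_p .
\end{equation}
Put $DF=\int_0^1F\circ\tau_s\,ds$. For fixed $1<\lambda\le2$, define the averaging operator
\[
P_\ell F=\E_{q\in\cQ(\ell,\lambda\ell)}\tfrac12(F\circ\alpha_q+F\circ\beta_q).
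\]
The next lemma is where the constant $z_p$ enters.

\begin{lemma}\label{lem:split}
Fix $z>z_p$ and $1<\lambda\le2$. For all large $\ell$, every non-negative $F\in L^p(Y)$ is a sum of non-negative functions $G$ and $H$ with
\[
DG\ll\frac1\ell\int_{-2\ell}^{2\ell}F\circ\tau_s\,ds,\qquad
\int_YP_\ell H\cdot H^{p-1}\le z\norm H_p^p .
\]
\end{lemma}

\begin{proof}
Let $M$ be a large constant. Cut each line into unit intervals, and group these into blocks of $\lceil\ell\rceil$ consecutive intervals. Call an interval \emph{heavy} if the integral of $F$ over it exceeds $M/\ell$ times the integral over its block. Each block has at most $\ell/M$ heavy intervals. Let $\mathcal H$ be the union of the heavy intervals, and put $H=F1_{\mathcal H}$ and $G=F-H$. The bound on $DG$ holds with constant $2M$.

For fixed $y\in Y$, the points $\tau_{s_q}y$ with $q\in\cQ(\ell,\lambda\ell)$ lie in at most three blocks. By \eqref{eq:cheb}, they lie in $\mathcal H$ with probability at most $\eta=O_\lambda(1/M)$. Write $H=H_q+H_q'$, where $H_q'(y)=H(y)1_{\mathcal H}(\tau_{s_q}y)$. Then
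\begin{equation}\label{eq:bad}
\E_q\norm{H_q'}_p^p\le\eta\norm H_p^p .
\end{equation}

Let $\chi$ be the indicator of $\{H_q>0\}$. By construction $\chi\cdot\chi\circ\tau_{s_q}=0$. Since $\beta_q^{-1}=\tau_{s_q}\alpha_q$ and $\alpha_q^{-1}=\tau_{s_q}\beta_q$ by \eqref{eq:key},
\[
\chi\circ\alpha_q+\chi\circ\beta_q^{-1}\le1,\qquad\chi\circ\beta_q+\chi\circ\alpha_q^{-1}\le1 .
\]
For $\gamma\in\{\alpha_q,\beta_q\}$, apply \eqref{eq:young} on the set where both $H_q\circ\gamma$ and $H_q$ are positive. After a change of variable this gives
\[
\int H_q\circ\gamma\cdot H_q^{p-1}\le z_p\int H_q^p\,(\chi\circ\gamma^{-1}+\chi\circ\gamma).
\]
Averaging over the two choices of $\gamma$, we obtain
\[
\int\tfrac12(H_q\circ\alpha_q+H_q\circ\beta_q)H_q^{p-1}\le z_p\norm H_p^p .
\]
As $H_q$ and $H'_q$ have disjoint supports, replacing $H_q$ by $H$ on the left adds at most $\norm{H_q'}_p\norm H_p^{p-1}+\norm H_p\norm{H_q'}_p^{p-1}$. By \eqref{eq:bad} and Jensen's inequality,
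\[
\int P_\ell H\cdot H^{p-1}\le\big(z_p+\eta^{1/p}+\eta^{1/p'}\big)\norm H_p^p .
\]
Take $M$ large enough that the bracket is at most $z$.
\end{proof}

We apply the lemma repeatedly, from large primes to small ones.

\begin{lemma}\label{lem:line}
If $k\theta(1-z_p)>1/p$, then $\norm{DZ_L^\theta E}_*\ll L^{-1/p}\norm E_p$ for all $L\ge1$ and all non-negative $E\in L^p(Y)$.
\end{lemma}

\begin{proof}
Choose $z_p<z<z'<1$ and $0<\theta'<\theta$ with $\kappa:=k\theta'(1-z')>1/p$. Let $P$ be an averaging operator, and let $H\ge0$ satisfy $\norm H_p=1$ and $\int PH\cdot H^{p-1}\le z$. We have $e^{t(P-I)}H=H+t(PH-H)+O(t^2)$ in $L^p$. Expanding the $p$-th power gives
\[
\norm{e^{t(P-I)}H}_p^p\le1-pt(1-z)+O(t^{\min(p,2)}),
\]
uniformly in $P$ and $H$. We may therefore fix a small $t>0$ such that $\lambda:=e^{t/(k\theta')}\le2$ and, for all such $P$ and $H$,
\begin{equation}\label{eq:contract}
\norm{e^{t(P-I)}H}_p\le e^{-t(1-z')}=\lambda^{-\kappa}.
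\end{equation}

By \eqref{eq:cheb} and $\theta'<\theta$, there are constants $c,C>0$ such that for $C\le\ell\le cL$, Lemma \ref{lem:split} applies and
\[
t\le k\theta e^{-\lambda\ell/L}\sum_{q\in\cQ(\ell,\lambda\ell)}\frac1q .
\]
Put $\ell_j=cL\lambda^{-j}$, and let $r\ge0$ be the first index with $\ell_r<C$. The sets $\cQ(\ell_j,\lambda\ell_j)$ are disjoint. By the last display, subtracting $\sum_{j<r}t(P_{\ell_j}-I)$ from the exponent in \eqref{eq:Z} leaves non-negative coefficients. Hence
\[
Z_L^\theta=V\prod_{j<r}e^{t(P_{\ell_j}-I)}
\]
for some averaging operator $V$.

Set $E_0=E$. For $j<r$, split $E_j=G_j+H_j$ by Lemma \ref{lem:split} at scale $\ell_j$, and put $E_{j+1}=e^{t(P_{\ell_j}-I)}H_j$. By \eqref{eq:contract}, $\norm{E_j}_p\le\lambda^{-j\kappa}\norm E_p$. Moreover
\[
Z_L^\theta E=\sum_{j<r}V_jG_j+VE_r
\]
for certain averaging operators $V_j$. These are positive contractions commuting with $\tau_s$, so Lemma \ref{lem:split} and \eqref{eq:holder} give
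\[
\norm{DV_jG_j}_*\ll\ell_j^{-1/p}\norm{E_j}_p\ll L^{-1/p}\lambda^{-j(\kappa-1/p)}\norm E_p .
\]
Since $\kappa>1/p$, the sum over $j$ is $\ll L^{-1/p}\norm E_p$. Finally, $\norm{DVE_r}_*\le\norm{E_r}_p\le\lambda^{-r/p}\norm E_p$, and $\lambda^{-r}\ll1/L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
For $k=1$ this is Lemma \ref{lem:line}. For $k=2$ we must pass from an integral over all lines to the lines with $v$ near $0$. We do so using one further prime.

For $W\ge0$ let $N_W(v)=\norm{\sup_sDW(\cdot,(v+s,s))}_{L^p(X)}$, so that $\norm{N_W}_{L^p(\R)}=\norm{DW}_*$. By Minkowski's inequality,
\[
\Big\lVert\sup_uJW(\cdot,u\one)\Big\rVert_p\le\Theta(W):=\int_{-1}^1N_W(v)\,dv\ll\norm{DW}_* .
\]
The functional $\Theta$ is monotone and sublinear. Applying $S_{n,i}$ to $W$ translates $N_W$ by $\pm\log n$. The coefficient of $S_{n,i}$ in $B_\ell$ is at most $\ell^{-1}\Lambda(n)n^{-1-1/(2\ell)}$. So \eqref{eq:cheb} and H\"older's inequality give
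\begin{equation}\label{eq:trace}
\Theta(B_\ell W)\ll\frac1\ell\int_\R e^{-|v|/(2\ell)}N_W(v)\,dv\ll\ell^{-1/p}\norm{DW}_* .
\end{equation}

Comparing power series, $e^{\theta B_\ell}\le I+B_\ell e^{\theta B_\ell}$ on non-negative functions. Thus \eqref{eq:step} gives
\[
Z_{2\ell}^\theta E\le(\zeta_\ell/\zeta_{2\ell})^{2\theta}Z_\ell^\theta E+B_\ell Z_{2\ell}^\theta E .
\]
Iterating, and using $\zeta_\ell\asymp\ell$,
\[
Z_L^\theta E\ll L^{-2\theta}Z_1^\theta E+\sum_{\ell<L\text{ dyadic}}(\ell/L)^{2\theta}B_\ell Z_{2\ell}^\theta E .
\]
By \eqref{eq:trace} and Lemma \ref{lem:line},
\[
\Theta(Z_L^\theta E)\ll\sum_{\ell\le L\text{ dyadic}}(\ell/L)^{2\theta}\ell^{-2/p}\norm E_p\ll L^{-2/p}\norm E_p .
\]
The last step uses $\theta\ge2\theta(1-z_p)>1/p$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp} and the Corollaries}\label{sec:sharp}

Write $Mf=\sup_uA_u|f|$. By \eqref{eq:reg}, this is comparable to the maximal function over integers $N$. For large $L$ define
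\[
H(x)=\sum_{q\le e^L}x_q\log q .
\]
If $n\le e^L$ is squarefree and $x_q=1$ for all $q\mid n$, then $H(T_nx)=H(x)-\log n$. So we can choose the scale, depending on $x$, to send all such $n$ of nearly maximal size close to one level set of $H$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
Here $k=2$. By Lemma \ref{lem:sawyer} and Marcinkiewicz interpolation with $L^\infty$, it suffices to show that $M$ is unbounded on $L^p$ for each $1<p<p_*$.

Let $\nu$ be the product measure under which $x_q=1$ with probability $1/p'$ for $q\le e^L$, and with probability $\frac12$ for other $q$. Put $g=(d\nu/d\mu)^{1/p}$. Changing a coordinate $q\le e^L$ from $1$ to $0$ multiplies $g$ by $(p'/p)^{1/p}$. Take $K$ from Lemma \ref{lem:pairs} with $z=z_p$. For $c$ uniformly distributed in $[0,L)$, put
\[
f_c=g\cdot1_{\{H-c\,\in\,[0,2\log K]+L\Z\}},\qquad\text{so that}\qquad\E_c\norm{f_c}_p^p\ll1/L .
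\]

Given $x$ and $c$, choose $u\in[L/2,L)$ with $2u\equiv H(x)-c\pmod L$. For fixed $x$, this $u$ is uniformly distributed. Suppose that $m,n\in(e^u/K,e^u]$, that $mn$ is squarefree, and that $x_q=1$ for all $q\mid mn$. Then $H(T_{m/n}x)-c\equiv2u-\log(mn)\in[0,2\log K]$, and so
\[
f_c(T_{m/n}x)=(p'/p)^{\Omega(mn)/p}g(x).
\]
The condition on $x$ has $\nu$-measure $(1/p')^{\Omega(mn)}$, and $(1/p')(p'/p)^{1/p}=z_p$. Since $\norm{g^{p-1}}_{p'}=1$, Lemma \ref{lem:pairs} gives
\[
\E_c\norm{Mf_c}_p\ge\E_c\int Mf_c\cdot g^{p-1}\,d\mu
\ge\frac2L\int_{L/2}^Le^{-2u}\sum_{\substack{e^u/K<m,n\le e^u\\ mn\text{ squarefree}}}z_p^{\Omega(mn)}\,du\gg L^{-2(1-z_p)} .
\]
If $M$ were bounded on $L^p$, the left side would be $O(L^{-1/p})$. This is impossible for large $L$, because $2(1-z_p)<1/p$ when $1<p<p_*$.
\end{proof}

The second example reflects the arcsine law for divisors \cite{DDT}. The same law describes the projection of a circle onto a line, and $p>2$ is also the range of Bourgain's circular maximal theorem \cite{Bourgain86}.

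\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
Here $k=1$. For $c$ uniformly distributed in $[0,L/2)$, let $f_c(x)=(1+t)^{-1/2}$, where $t\in[0,L/2)$ is congruent to $H(x)-c$ modulo $L/2$. Then $\E_c\norm{f_c}_2^2\ll(\log L)/L$. Choose $u\in[L/2,L)$ congruent to $H(x)-c$ modulo $L/2$. Again $u$ is uniformly distributed for fixed $x$.

Take $K$ from Lemma \ref{lem:pairs} with $z=\frac12$. For $1\le j\le L/(8\log K)$, consider pairs with
\[
K^{j-1}<a\le K^j,\qquad e^uK^{-j-1}<b\le e^uK^{-j},\qquad ab\text{ squarefree}.
\]
Suppose that $x_q=0$ for $q\mid a$ and $x_q=1$ for $q\mid b$, an event of measure $2^{-\Omega(ab)}$. Then
\[
H(T_{ab}x)-c\equiv u+\log a-\log b\in[0,(2j+1)\log K]\subset[0,L/2),
\]
so $f_c(T_{ab}x)\gg j^{-1/2}$. Given $x$, the product $ab\le e^u$ determines $a$, $b$ and $j$. Hence Lemma \ref{lem:pairs} gives
\[
\E_c\norm{Mf_c}_1\gg\sum_jj^{-1/2}(jL)^{-1/2}\gg L^{-1/2}\log L .
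\]
On a probability space, weak type $(2,2)$ implies $\norm{Mf}_1\ll\norm f_2$. This would force $\log L\ll\sqrt{\log L}$. So $M$ is not of weak type $(2,2)$, and Lemma \ref{lem:sawyer} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:height}]
With $k=2$ and $\boldsymbol\mu$ the M\"obius function,
\[
\frac1{N^2}\sum_{\substack{m,n\le N\\(m,n)=1}}f(T_{m/n}x)=\sum_{g\le N}\frac{\boldsymbol\mu(g)}{g^2}A_{\log(N/g)}f(x).
\]
By Theorem \ref{thm:ratio} and dominated convergence, this converges for almost every $x$. The same expression with $f=1$ tends to $6/\pi^2$, and we divide by it. On $\widehat\Q$, the dilates of a non-trivial character by distinct rationals are orthonormal, so their averages tend to $0$ in $L^2$. By density of trigonometric polynomials, the limit is $\int f\,d\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:additive}]
Apply Theorem \ref{thm:ratio} to $T_{m/n}=T^{a(m)-a(n)}$. If $a=\Omega$, the spectral multiplier of the average is $|N^{-1}\sum_{n\le N}z^{\Omega(n)}|^2$, which tends to $0$ for every $z\ne1$ on the unit circle (see \cite{BR}). So the limit is the projection of $f$ onto the $T$-invariant functions.
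\end{proof}

\begin{thebibliography}{99}

\bibitem{BMS} V. Bergelson, S. Mondal and Y. Son, \emph{Weighted ergodic averages along subpolynomials in Hardy fields and applications}, arXiv:2609.14939.

\bibitem{BRR} V. Bergelson, M. Reilly and F. K. Richter, \emph{Weighted averages of arithmetic functions and applications to equidistribution and ergodic theory}, arXiv:2604.07186.

\bibitem{BR} V. Bergelson and F. K. Richter, \emph{Dynamical generalizations of the prime number theorem and disjointness of additive and multiplicative semigroup actions}, Duke Math. J. 171 (2022).

\bibitem{Bourgain86} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986).

\bibitem{Bourgain88} J. Bourgain, \emph{Almost sure convergence and bounded entropy}, Israel J. Math. 63 (1988).

\bibitem{Bufetov} A. I. Bufetov, \emph{Convergence of spherical averages for actions of free groups}, Ann. of Math. 155 (2002).

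\bibitem{CD} D. C\'espedes and S. Donoso, \emph{Pointwise ergodic averages along the Omega function in number fields}, arXiv:2601.16136.

\bibitem{DDT} J.-M. Deshouillers, F. Dress and G. Tenenbaum, \emph{Lois de r\'epartition des diviseurs, 1}, Acta Arith. 34 (1979).

\bibitem{FKM} N. Frantzikinakis, O. Klurman and J. Moreira, \emph{Partition regularity of Pythagorean pairs}, Forum Math. Pi 13 (2025).

\bibitem{Halasz} G. Hal\'asz, \emph{\"Uber die Mittelwerte multiplikativer zahlentheoretischer Funktionen}, Acta Math. Acad. Sci. Hungar. 19 (1968).

\bibitem{Hildebrand} A. Hildebrand, \emph{On Wirsing's mean value theorem for multiplicative functions}, Bull. London Math. Soc. 18 (1986).

\bibitem{Lindenstrauss} E. Lindenstrauss, \emph{Pointwise theorems for amenable groups}, Invent. Math. 146 (2001).

\bibitem{Loyd} K. Loyd, \emph{A dynamical approach to the asymptotic behavior of the sequence $\Omega(n)$}, Ergodic Theory Dynam. Systems 43 (2023).

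\bibitem{LM} K. Loyd and S. Mondal, \emph{Ergodic averages along sequences of slow growth}, J. London Math. Soc. 111 (2025).

\bibitem{Marstrand} J. M. Marstrand, \emph{On Khinchin's conjecture about strong uniform distribution}, Proc. London Math. Soc. 21 (1970).

\bibitem{Rota} G.-C. Rota, \emph{An ``Alternierende Verfahren'' for general positive operators}, Bull. Amer. Math. Soc. 68 (1962).

\bibitem{Sawyer} S. Sawyer, \emph{Maximal inequalities of weak type}, Ann. of Math. 84 (1966).

\bibitem{Tenenbaum} G. Tenenbaum, \emph{Introduction to Analytic and Probabilistic Number Theory}, 3rd ed., Amer. Math. Soc., 2015.

\bibitem{Wirsing} E. Wirsing, \emph{Das asymptotische Verhalten von Summen \"uber multiplikative Funktionen II}, Acta Math. Acad. Sci. Hungar. 18 (1967).

\end{thebibliography}

\end{document}
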